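\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\N{\mathbb N}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\m{\mathcal M}
\def\U{\mathcal U}
\def\K{\mathcal K}
\def\w{\mathbb W}
\newcommand{\var}{\operatorname{var}}
\newcommand{\htop}{h_{\rm top}}

\numberwithin{equation}{section}

\begin{document}

\title[Typical periodic optimization for Lyapunov exponents]{Typical periodic optimization for Lyapunov exponents: Smooth circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a conjecture of Jenkinson \& Morris. For each $r=2,3,\ldots,\infty$, every map in an open dense set of $C^r$ expanding circle maps has a unique Lyapunov minimizing measure, and this measure is periodic. The same holds for Lyapunov maximizing measures. The conjecture was previously known for $r=2$.

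The result extends to the space of all $C^r$ self-maps of the circle. For real analytic expanding maps it holds almost surely.

The proof adapts the countable maximizable families of Huang, Jenkinson, Xu \& Zhang to a problem in which the function being optimized is determined by the map.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

Let $T$ be a $C^1$ self-map of the circle $\T=\R/\mathbb Z$. Each $T$-invariant Borel probability measure $\mu$ has a \emph{Lyapunov exponent}
\begin{equation}\label{exponent}
\int\log|T'|\,d\mu\ \in[-\infty,\infty),
\end{equation}
and $\mu$ is \emph{Lyapunov minimizing} (respectively \emph{maximizing}) if no invariant measure has a smaller (respectively larger) exponent. We say that $T$ has \emph{periodic Lyapunov optimization} if it has exactly one measure of each kind, and each of them is carried by a periodic orbit. The map is \emph{expanding} if $|(T^n)'|>1$ everywhere, for some $n\ge1$.

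Hunt \& Ott \cite{HO96} and Yuan \& Hunt \cite{YH99} predicted that, for a fixed chaotic map, the integral of a typical regular function is optimized on a periodic orbit. For hyperbolic maps and Lipschitz or $C^1$ functions, the topological form of this prediction was proved by Contreras \cite{Con16} and by Huang, Lian, Ma, Xu \& Zhang \cite{HLMXZ}. The probabilistic form is studied in \cite{BZ16,HKL26}. Gao, Shen \& Zhang \cite{GSZ25} reached functions of arbitrary smoothness over analytic expanding circle maps, and Hao, Huang, Jenkinson \& Li \cite{HHJL26} allowed the map and the function to vary independently.

In (\ref{exponent}) there is no function to choose, and it is the map that is required to be typical. This problem goes back to Contreras, Lopes \& Thieullen \cite{CLT01}, who studied it for expanding maps with H\"older derivative. Jenkinson \& Morris \cite{JM08} showed that periodicity fails for generic $C^1$ expanding maps. They conjectured that, for each integer $r\ge2$, a generic $C^r$ expanding map has a unique Lyapunov minimizing measure, and that it has finite support. Huang, Xu \& Yang \cite{HXY} proved the case $r=2$, where $\log|T'|$ has only one derivative and the methods of \cite{Con16,HLMXZ} can be brought to bear. For $r\ge3$, the best result known to us is that of Gao \& Shen \cite{GS24}, which gives zero entropy in place of periodicity. We prove the conjecture in full:

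\begin{thm}\label{expandingintro}
For each $r\in\{2,3,\ldots,\infty\}$, the space of $C^r$ expanding circle maps contains an open dense set of maps with periodic Lyapunov optimization.
\end{thm}

The proof works on any hyperbolic repeller in the circle. Hyperbolicity is dense in dimension one \cite{KSS07}, so the assumption of expansion can be removed:

\begin{thm}\label{allmapsintro}
For each $r\in\{2,3,\ldots,\infty\}$, the space $C^r(\T,\T)$ contains an open dense set of maps with periodic Lyapunov optimization.
\end{thm}

The property is also typical in a probabilistic sense. Let $e_1,e_2,\ldots$ list the functions $1$, $\cos2\pi kx$, $\sin 2\pi kx$ in order of increasing frequency, and give $\Theta=[-1,1]^\N$ the product of normalised Lebesgue measures.

\begin{thm}\label{analyticintro}
Let $T:\T\to\T$ be real analytic, and let $\epsilon_j>0$ tend to zero exponentially fast. For almost every $t\in\Theta$, if the map $T+\sum_jt_j\epsilon_je_j$ is expanding then it has periodic Lyapunov optimization.
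\end{thm}

Two things separate this problem from the one with a free function. A change in $\log|T'|$ moves every orbit, so the optimal value is not a convex function of the perturbation. Moreover, not every change is available: for instance, $-\log|T'|$ has zero pressure for every smooth expanding map.

Our way around this comes from the recent article of Huang, Jenkinson, Xu \& Zhang \cite[\S\S5--6]{HJXZ26}. They find countably many subsystems, one of which always carries a maximizing measure. By Baire's theorem, a single subsystem does so locally on an open dense set of functions. They then solve the problem on that subsystem and extend the required perturbation to the whole space. Their subsystems are shifts of finite type, for which the answer was already known, and the extension is McShane's.

Our subsystems are the invariant sets of small entropy. These have zero Lebesgue measure, and this supplies the extension step: on such a set, a prescribed change in $\log|T'|$ can be realised by a perturbation of $T$ that hardly moves the orbits. It remains to solve the problem on each subsystem. We show that, for almost every map, a minimal optimizing set in the subsystem obeys an order relation. If the set is infinite, this relation forces it to carry a non-trivial invariant distribution of total mass zero. The optimal value is almost everywhere twice differentiable, and we show that this rules out such a distribution.

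The order relation is a form of the Sturmian-like property of \cite{GSZ25}, which descends from Bousch \cite{Bou00}. As in \cite{GSZ25}, it is obtained from a transversality argument in the style of Tsujii \cite{Tsu01}. Other borrowed ideas are credited where they occur. Our argument uses the order of the circle, and we make no claim in higher dimensions.

Section \ref{prelim} fixes notation. Section \ref{reduction} computes the effect of perturbing the map and proves the extension step. The countable family is constructed in Section \ref{families}. Section \ref{typical} establishes two properties of almost every map, and Section \ref{symbolic} shows that together they imply periodicity. The three theorems are deduced in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

Let $d$ be the usual distance on $\T$. \emph{Smooth} means $C^\infty$, and a set $Z$ is \emph{invariant} if $T(Z)\subseteq Z$. The letter $C$ denotes constants whose value may change from line to line.

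\begin{defn}
A non-empty compact invariant set $\Lambda$ is a \emph{repeller} for $T$ if $|(T^n)'|>1$ on $\Lambda$ for some $n\ge1$, and $\Lambda=\bigcap_{k\ge0}T^{-k}V$ for some neighbourhood $V$ of $\Lambda$.
\end{defn}

Fix a smooth map $T$, called the \emph{base map}, with a repeller $\Lambda$. By standard theory (see \cite[Chs.~4 and 6]{PU10}), there are $\delta>0$, $\lambda>1$ and a bounded open neighbourhood $\U$ of $T$ in $C^2(\T,\T)$ such that the following hold, with uniform constants, for all $S\in\U$.

\begin{itemize}
\item[(R1)] $S$ has a repeller $\Lambda_S$, and there is a homeomorphism $h_S:\Lambda\to\Lambda_S$ with $h_S\circ T=S\circ h_S$. It depends continuously on $S$, and it moves points by at most $\min(\delta/4,\,C\|S-T\|_\infty)$.
\item[(R2)] For $x\in\Lambda_S$, the inverse branch of $S^n$ taking $S^nx$ to $x$ is defined on the $\delta$-neighbourhood of $S^nx$. Its derivative has modulus at most $C\lambda^{-n}$, and it takes points of $\Lambda_S$ into $\Lambda_S$. Its image contains every $y$ with $d(S^kx,S^ky)\le\delta$ for $0\le k\le n$.
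\item[(R3)] For small $\eta$, each periodic $\eta$-pseudo-orbit in $\Lambda_S$ is $C\eta$-shadowed by a periodic orbit in $\Lambda_S$.
\end{itemize}

Any smooth member of $\U$ may be taken as the base map in place of $T$, with the same $\lambda$. We shall do this freely.

\begin{notation}
Fix a sign $\sigma\in\{1,-1\}$, and write $f=\sigma\log|T'|$. Let $\m$ be the set of $T$-invariant probability measures on $\Lambda$. For $S\in\U$, put
$$F_S=\sigma\log|S'|\circ h_S,\qquad \beta(S)=\max_{\nu\in\m}\int F_S\,d\nu .$$
A measure attaining this maximum is \emph{maximizing} for $S$. Its image under $h_S$ has the largest exponent on $\Lambda_S$ if $\sigma=1$, and the smallest if $\sigma=-1$. Following \cite{HJXZ26}, a closed invariant set $K\subseteq\Lambda$ is \emph{maximizable} for $S$ if it carries a maximizing measure for $S$. The \emph{deficit} of $\nu\in\m$ is
$$D(\nu)=\beta(T)-\int f\,d\nu .$$
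\end{notation}

We shall use the Ma\~n\'e lemma (cf.~\cite{Bou00,CLT01}). The proof is recalled because $\Lambda$ need not be transitive.

\begin{lem}\label{mane}
There is a Lipschitz function $u:\Lambda\to\R$ such that
\begin{equation}\label{subaction}
f+u-u\circ T\le\beta(T)\quad\text{on }\Lambda .
\end{equation}
Equality holds on the support $Z$ of any maximizing measure, and every invariant measure on $Z$ is maximizing. The same statements hold on $\Lambda_S$ for every $S\in\U$.
\end{lem}

\begin{proof}
Let $u(x)$ be the supremum of $\sum_{k<n}(f(T^ky)-\beta(T))$ over $n\ge0$ and $y\in\Lambda\cap T^{-n}x$. Cover $\Lambda$ by $m$ sets of small diameter. Any orbit segment splits into at most $m$ single steps and at most $m$ segments that start and end in the same set. By (R3) and (R2), the sum along a segment of the second kind is at most $C$. So $u$ is finite. It is Lipschitz by (R2), and it clearly satisfies (\ref{subaction}). Integrating (\ref{subaction}) gives the other assertions. Only the Lipschitz property of $f$ was used, so the argument applies to every $S\in\U$.
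\end{proof}

\begin{notation}
Points $x,y\in\Lambda$ are \emph{$n$-close} if $d(T^kx,T^ky)\le\delta/2$ for $0\le k\le n$. In this case $d(h_Sx,h_Sy)\le C\lambda^{-n}$ for all $S\in\U$. For $g:\Lambda\to\R$, let $\var_ng$ be the supremum of $|g(x)-g(y)|$ over $n$-close pairs, and put
$$\|g\|=\|g\|_\infty+\sup_{n\ge0}\lambda^{n/2}\var_ng .$$
A family of functions is \emph{tame} if $\var_ng\le C(n+1)\lambda^{-n}$ for all its members and all $n$, with a single constant $C$.
\end{notation}

Since $\var_ng\le2\|g\|_\infty$, uniform convergence within a tame family implies convergence in $\|\cdot\|$.

\section{Perturbing the map, and subsystem reduction}\label{reduction}

For smooth $v:\T\to\R$, define functions on $\Lambda$ by
\begin{equation}\label{Gv}
X_v=-\sum_{k\ge0}\frac{v\circ T^k}{(T^{k+1})'},\qquad G_v=\sigma\,\frac{v'+T''X_v}{T'} .
\end{equation}

\begin{lem}\label{dependence}
\begin{itemize}
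\item[(a)] The maps $s\mapsto h_{T+sv}$ and $s\mapsto F_{T+sv}$ are smooth near $s=0$, for the uniform norm. Their derivatives at $0$ are $X_v$ and $G_v$.
\item[(b)] We have $\|X_v\|_\infty\le C\|v\|_\infty$ and $\var_nX_v\le C(n+1)\lambda^{-n}\|v\|_{C^1}$. In particular $\|G_v\|\le C\|v\|_{C^2}$.
\item[(c)] The map $S\mapsto F_S$ is continuous from $\U$ to the norm $\|\cdot\|$, and $\|F_{T+sv}-F_T-sG_v\|=o(s)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Apply the implicit function theorem to the equation $h\circ T=(T+sv)\circ h$, in the space of continuous maps. The linearised equation is $X\circ T-T'X=v$. It has a unique continuous solution, given by the series in (\ref{Gv}). The chain rule then gives $G_v$.

(b) The $k$th term of the series is at most $C\lambda^{-k}\|v\|_\infty$ in modulus. Suppose that $x,y$ are $n$-close and $k\le n$. Then $v\circ T^k$ differs at $x$ and $y$ by at most $C\lambda^{k-n}\|v\|_{C^1}$, and $\log|(T^{k+1})'|$ differs by at most $C\lambda^{k-n}$. So each term with $k\le n$ varies by at most $C\lambda^{-n}\|v\|_{C^1}$, as does the tail of the series.

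(c) The functions $F_S$ form a tame family, and they depend continuously on $S$ in the uniform norm. By (a) and (b), applied with the base maps $T+sv$, the derivatives $\partial_sF_{T+sv}$ form a tame family for small $s$. So the quotients $(F_{T+sv}-F_T)/s$ form a tame family too, and they converge uniformly to $G_v$.
\end{proof}

The next result takes the place of McShane's theorem in \cite{HJXZ26}. It allows any smooth change of $f$ on a subsystem of zero Lebesgue measure to be approximated by changes of the map.

\begin{notation}
For smooth $\psi:\T\to[0,1]$, let $c_\psi=\sigma\int T'\psi\,dx$. Define $v_\psi:\T\to\R$ by $v_\psi(0)=0$ and $v_\psi'=\sigma T'\psi-c_\psi$. Let $|\psi|$ denote the Lebesgue measure of the support of $\psi$.
\end{notation}

\begin{prop}\label{realise} (Subsystem Reduction)

\noindent
The norm $\|G_{v_\psi}-\psi\|$ tends to zero as $|\psi|\to0$, uniformly in $\psi$.
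\end{prop}

\begin{proof}
We have
\begin{equation}\label{vbounds}
|c_\psi|+\|v_\psi\|_\infty\le C|\psi|,\qquad\|v_\psi'\|_\infty\le C .
\end{equation}
Also $G_{v_\psi}-\psi=\sigma(T''X_{v_\psi}-c_\psi)/T'$. By Lemma \ref{dependence}(b), these functions form a tame family and have uniform norm at most $C|\psi|$.
\end{proof}

A first consequence is that a periodic maximizing measure can be locked in place, as is familiar when the function is free (cf.~\cite{YH99,BZ16}).

\begin{lem}\label{locking}
Let $\mu$ be the invariant measure on a periodic orbit $O\subseteq\Lambda$.
\begin{itemize}
\item[(a)] There are a smooth function $v$ and $\kappa>0$ such that, if $\|g-G_v\|\le\kappa$, then $\int g\,d\nu<\int g\,d\mu$ for all $\nu\in\m\setminus\{\mu\}$.
\item[(b)] Suppose that $\mu$ is maximizing for $T$. Then, for all small $s>0$, it is the unique maximizing measure for every map in a $C^2$ neighbourhood of $T+sv$.
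\end{itemize}
\end{lem}

\begin{proof}
(a) Choose a neighbourhood $N$ of $O$ so small that any point of $\Lambda$ whose orbit stays in $N$ up to time $n$ is $n$-close to a point of $O$. Let $\tau(x)$ be the first time $n\ge0$ at which $T^nx\notin N$. It is finite for $x\notin O$. So $\nu(\Lambda\setminus N)>0$ for $\nu\neq\mu$, and by invariance $\nu(\tau=n)\le\nu(\Lambda\setminus N)$.

If $q$ is the period of $O$, then $\frac1q\sum_{k<q}g(T^kx)$ differs from $\int g\,d\mu$ by at most $C\|g\|\lambda^{-\tau(x)/2}$. Integration gives a constant $C_O$ with
\begin{equation}\label{wasserstein}
\Big|\int g\,d\nu-\int g\,d\mu\Big|\le C_O\|g\|\,\nu(\Lambda\setminus N).
\end{equation}
Let $\kappa=1/(4C_O)$. By Proposition \ref{realise}, we can choose $\psi$ equal to $1$ on $O$ and supported in $N$, with $\|G_{v_\psi}-\psi\|\le\kappa$. Put $v=v_\psi$. We have $\int\psi\,d\mu-\int\psi\,d\nu\ge\nu(\Lambda\setminus N)$. Applying (\ref{wasserstein}) to $g-\psi$ gives $\int g\,d\mu-\int g\,d\nu\ge\frac12\nu(\Lambda\setminus N)$.

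(b) By Lemma \ref{dependence}(c), if $s$ is small and $S$ is close enough to $T+sv$, then $F_S=F_T+sg$ with $\|g-G_v\|\le\kappa$. Now use (a).
\end{proof}

\section{A countable maximizable family}\label{families}

\begin{defn}
Put $\epsilon_0=\frac15\log\lambda$. A closed invariant set $K\subseteq\Lambda$ is \emph{thin} if its topological entropy satisfies $\htop(K)<\epsilon_0$. Let $\K$ be the countable family of non-empty thin sets of the form $\Lambda\cap\bigcap_{n\ge0}T^{-n}W$, where $W$ is a finite union of closed arcs with rational endpoints.
\end{defn}

For every $n$, a thin set is covered by at most $Ce^{\epsilon_0n}$ sets, each consisting of mutually $n$-close points. These sets have diameter at most $C\lambda^{-n}$, so a thin set has zero Lebesgue measure.

\begin{lem}\label{contained}
If all maximizing measures for $S\in\U$ have entropy less than $\epsilon_0$, then some $K\in\K$ is maximizable for $S$.
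\end{lem}

\begin{proof}
The map $T|_\Lambda$ is expansive, so entropy is upper semi-continuous on $\m$. Let $Z$ be the support of a maximizing measure. It is thin, by Lemma \ref{mane} and the variational principle. Take finite unions $W_j$ of closed rational arcs that decrease to $Z$. The sets $K_j=\Lambda\cap\bigcap_nT^{-n}W_j$ also decrease to $Z$. By upper semi-continuity, $\limsup_j\htop(K_j)\le\htop(Z)$. So $K_j\in\K$ for large $j$.
\end{proof}

The hypothesis of Lemma \ref{contained} can be achieved by a small perturbation. We follow the argument of Morris \cite{Mor08}, which rests on the following approximation theorem of Bressaud \& Quas \cite{BQ07}; for the form used here see \cite[\S3]{HLMXZ}.

\begin{lem}\label{BQ}
Let $Z\subseteq\Lambda$ be non-empty, closed and invariant, and let $k\ge1$. For all large $n$ there is a periodic orbit in $\Lambda$, of period at most $n$, all of whose points lie within $n^{-k}$ of $Z$.
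\end{lem}

\begin{lem}\label{entropy}
For each $r\in\N$ with $r\ge2$, there are smooth maps arbitrarily $C^r$-close to $T$ all of whose maximizing measures have entropy less than $\epsilon_0$.
\end{lem}

\begin{proof}
Let $A\ge2$ be an upper bound for $|T'|$, and fix an integer $m\ge2$ with $2\log A<m\epsilon_0$. For large $n$, put $\rho=n^{-m}$ and $s=\rho^{r+1}$. Apply Lemma \ref{BQ} to the support of a maximizing measure, with $k>m(r+1)$. By Lemma \ref{mane}, the measure $\mu$ on the resulting orbit $O$ has $D(\mu)\le Cn^{-k}=o(s)$.

Let $B$ be the $\rho$-neighbourhood of $O$. By mollifying an indicator function, choose $\psi:\T\to[0,1]$ equal to $1$ on $O$ and supported in $B$, with $j$th derivative bounded by $C\rho^{-j}$ for $j\le r$. Then $S=T+sv_\psi$ tends to $T$ in $C^r$. By (\ref{vbounds}) and (R1), we have $|c_\psi|\le Cn\rho$, and $h_S$ moves points by at most $Csn\rho$. Hence, uniformly on $\Lambda$,
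$$F_S=f\circ h_S+s\,\psi\circ h_S+O(s^2+sn\rho)=f+s\psi+o(s).$$
Let $\nu$ be maximizing for $S$. Comparing it with $\mu$ gives $\int\psi\,d\nu\ge1-o(1)$, so $\nu(B)\ge1-o(1)$.

Fix a finite partition $\mathcal Q$ of $\T$ into arcs of positive length less than $\delta/2$. It generates for $T|_\Lambda$. Let $\ell=\lfloor\log(1/\rho)/(2\log A)\rfloor$. For $p\in O$ and $j<\ell$, the map $T^j$ is monotone on the $\rho$-ball about $p$, and the image has length at most $2\sqrt\rho$. So for large $n$ this image contains at most one endpoint of $\mathcal Q$. Therefore $B$ meets at most $n(\ell+1)$ atoms of $\bigvee_{j<\ell}T^{-j}\mathcal Q$. It follows that
$$h(\nu)\le\frac{\log2+\log\big(n(\ell+1)\big)}{\ell}+\nu(\Lambda\setminus B)\log\#\mathcal Q\le\frac{2\log A}{m}+o(1),$$
which is less than $\epsilon_0$ for large $n$.
\end{proof}

We can now apply the category argument of \cite{HJXZ26}, with maps in place of functions.

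\begin{notation}
For $r\in\{2,3,\ldots,\infty\}$, let $\U_r=\U\cap C^r(\T,\T)$, with the $C^r$ topology. For $K\in\K$, let $\U_r(K)$ be the set of $S\in\U_r$ for which $K$ is maximizable.
\end{notation}

\begin{prop}\label{baire}
The union of the interiors of the sets $\U_r(K)$, for $K\in\K$, is dense in $\U_r$.
\end{prop}

\begin{proof}
If $S_j\to S$, then any weak$^*$ limit of maximizing measures for $S_j$ is maximizing for $S$. So each $\U_r(K)$ is closed. Since entropy is upper semi-continuous, the maps that satisfy the hypothesis of Lemma \ref{contained} form an open subset of $\U_r$. This subset is dense, by Lemma \ref{entropy} applied to each smooth member of $\U_r$. It is covered by the countably many closed sets $\U_r(K)$, so the result follows from Baire's theorem.
\end{proof}

\section{Two properties of almost every map}\label{typical}

\begin{defn}
A \emph{cube} is a family
$$T_t=T_*+\sum_{j\ge1}t_j\epsilon_je_j\qquad(t\in\Theta)$$
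of members of $\U$, where $T_*$ is smooth, each $\epsilon_j$ is positive, and $\sum_j\epsilon_j\|e_j\|_{C^k}<\infty$ for every $k$.
\end{defn}

The first property says that a measure with small deficit responds to perturbations of the map in almost the same way as a maximizing measure. Almost everywhere differentiability is commonly used to prove uniqueness of maximizing measures (cf.~\cite{Mor21}). Here we need the second derivative.

\begin{defn}\label{regular}
The base map $T$ is \emph{regular} if for each trigonometric polynomial $v$ there are numbers $b_v$ and $C_v$ such that
\begin{equation}\label{quadratic}
\Big|\int G_v\,d\nu-b_v\Big|\le C_v\sqrt{D(\nu)}\quad\text{for all }\nu\in\m .
\end{equation}
A smooth member of $\U$ is regular if this holds when it is taken as the base map.
\end{defn}

\begin{lem}\label{aeregular}
Almost every member of a cube is regular.
\end{lem}

\begin{proof}
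Fix $j$ and all coordinates of $t$ other than $t_j$. By Lemma \ref{dependence}(a), the functions $t_j\mapsto\int F_{T_t}\,d\nu$ have second derivatives bounded independently of $\nu$. Their maximum $\beta(T_t)$ therefore becomes convex when a multiple of $t_j^2$ is added. So it has a second order Taylor expansion at almost every $t_j$. By Fubini's theorem, almost every $t$ has this property for all $j$.

Take such a $T_t$ as the base map $T$, and let $v=e_j$. There are $b$, $C$ and $s_0>0$ such that, for all $|s|\le s_0$ and $\nu\in\m$,
$$\int f\,d\nu+s\int G_v\,d\nu-Cs^2\le\beta(T+sv)\le\beta(T)+sb+Cs^2 .$$
Thus $s(\int G_v\,d\nu-b)\le D(\nu)+2Cs^2$. If $D(\nu)>0$, take $s=\pm\min(s_0,\sqrt{D(\nu)})$. If $D(\nu)=0$, let $s\to0$. Since $D$ is bounded, this gives (\ref{quadratic}) for $v=e_j$. The general case follows by linearity.
\end{proof}

The second property concerns \emph{backward orbits}, meaning sequences $a=(a_n)_{n\ge0}$ in $\Lambda$ with $Ta_{n+1}=a_n$. Put
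\begin{equation}\label{H}
H(a)=\sum_{n\ge1}\frac{f'(a_n)}{(T^n)'(a_n)} .
\end{equation}
For smooth $S\in\U$, let $H_S(a)$ be the corresponding sum for the map $S$, the function $\sigma\log|S'|$ and the backward orbit $(h_Sa_n)$. Uniformly over a cube,
\begin{equation}\label{Hclose}
|H_S(a)-H_S(a')|\le C\lambda^{-L}\quad\text{if $a_L$ and $a_L'$ are $2L$-close.}
\end{equation}
Indeed, $d(h_Sa_n,h_Sa'_n)\le C\lambda^{-L-n}$ for $n\le L$, so the $n$th terms differ by at most $C\lambda^{-L-n}$, while both tails are at most $C\lambda^{-L}$.

\begin{defn}
For a closed invariant set $K\subseteq\Lambda$, let $P(K)$ be the set of pairs $(a,b)$ of backward orbits in $K$ with $a_0=b_0$ and $a_1\ne b_1$. It is compact in the product topology, because $T$ is locally injective on $\Lambda$. A smooth map $S\in\U$ \emph{twists} $K$ if $H_S(a)\neq H_S(b)$ for all $(a,b)\in P(K)$.
\end{defn}

\begin{lem}\label{aetwist}
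If $K$ is thin, then almost every member of a cube twists $K$.
\end{lem}

\begin{proof}
Write $\xi_t(a,b)=H_{T_t}(a)-H_{T_t}(b)$. By Lemma \ref{dependence}, the series (\ref{H}) may be differentiated term by term, and each $\partial\xi/\partial t_j$ is continuous on $\Theta\times P(K)$.

We first show that at each point of $\Theta\times P(K)$ one of these derivatives is non-zero. Take the map in question as the base map $T$. We have $f'=\sigma T''/T'$, and the points $a_n$ move with velocity $X_v(a_n)$. So the derivative of $H_{T+sv}(a)$ at $s=0$ is
\begin{equation}\label{dH}
\sigma\sum_{n\ge1}\frac{v''(a_n)}{T'(a_n)\,(T^n)'(a_n)}+O\big(\|v\|_{C^1}\big).
\end{equation}
Distinct periodic points have distinct images, so one of $a_1,b_1$ is not periodic. Say this point is $c=a_1$. Take $v(x)=\frac12(x-c)^2\chi((x-c)/\rho)$, where $\chi$ is a bump function equal to $1$ near $0$. As $\rho\to0$, we have $\|v\|_{C^1}\to0$, while $v''$ stays bounded and converges pointwise to the indicator of $\{c\}$. By (\ref{dH}), the derivative of $H(a)-H(b)$ in the direction $v$ tends to
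\begin{equation}\label{limitder}
\frac{\sigma}{T'(c)}\Big(\sum_{n\ge1:\,a_n=c}\frac1{(T^n)'(c)}-\sum_{n\ge1:\,b_n=c}\frac1{(T^n)'(c)}\Big).
\end{equation}
As $c$ is not periodic, the first sum equals $1/T'(c)$, and the second has at most one term. If it has a term, with index $n$, then $n\ge2$ and $T^{n-1}a_0=a_0$. That term is then $1/T'(c)$ divided by the multiplier $(T^{n-1})'(a_0)$, which has modulus greater than $1$. So (\ref{limitder}) is non-zero. The derivative is linear in $v$ and continuous for the $C^2$ norm, so it is also non-zero for some $v=e_j$.

By compactness, $\Theta\times P(K)$ is covered by finitely many sets $U\times V$, where $U$ is a product of intervals and some $|\partial\xi/\partial t_j|$ is bounded away from zero on $U\times V$. Fix one of these sets. By Fubini's theorem, for each $(a,b)\in V$ the set $\{t\in U:|\xi_t(a,b)|\le\eta\}$ has measure at most $C\eta$.

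Cover $K$ by at most $Ce^{2\epsilon_0L}$ sets of mutually $2L$-close points. Classify the pairs $(a,b)\in V$ by the sets that contain $a_L$ and $b_L$, and choose one pair from each non-empty class. If $\xi_t$ vanishes somewhere on $V$, then (\ref{Hclose}) gives $|\xi_t|\le C\lambda^{-L}$ at one of the chosen pairs. The set of such $t\in U$ therefore has measure at most $Ce^{4\epsilon_0L}\lambda^{-L}$. This tends to zero as $L\to\infty$.
\end{proof}

\section{Symbolic dynamics of maximizing sets}\label{symbolic}

The aim of this section is to solve the optimization problem on a thin subsystem:

\begin{thm}\label{core} (Periodic optimization on thin sets)

\noindent
Suppose that $T$ is regular, and that it twists a thin set $K$ which is maximizable for $T$. Then $T$ has a unique maximizing measure, and this measure is periodic.
\end{thm}

Assume these hypotheses. Take a maximizing measure carried by $K$, and let $Z$ be a minimal subset of its support. By Lemma \ref{mane}, equality holds in (\ref{subaction}) on $Z$, and every invariant measure on $Z$ is maximizing. \emph{Suppose that $Z$ is infinite.} We shall derive a contradiction.

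\begin{notation}
The set $Z$ has zero Lebesgue measure, so it is covered by the interiors of finitely many disjoint closed arcs $I_1,\ldots,I_m$ of length less than $\delta/4$. We take them so short that $T$ is monotone on each, with short image. For a word $w=w_0\ldots w_{L-1}$, put $I_w=\bigcap_{k<L}T^{-k}I_{w_k}$. Let $\w_L$ be the set of words of length $L$ for which $I_w$ meets $Z$. The sets $I_w$, for $w\in\w_L$, are disjoint arcs of length at most $C\lambda^{-L}$. A word $w\in\w_L$ is \emph{left special} if $pw\in\w_{L+1}$ for at least two letters $p$.
\end{notation}

In this way $Z$ is identified with an infinite minimal subshift. In particular $T(Z)=Z$, and $\#\w_{L+1}>\#\w_L$ for all $L$. The twist property restricts its language severely. The conclusion of the next lemma is closely related to the eventually dendric property of Dolce \& Perrin \cite{DP21}.

\begin{lem}\label{special}
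We have $\#\w_L\le CL$. Moreover, for all large $L$ and each $w\in\w_L$, there is at most one letter $q$ for which $wq$ is left special.
\end{lem}

\begin{proof}
Let $a$ be a backward orbit in $Z$, and let $\phi_n$ be the inverse branch of $T^n$ with $\phi_n(a_0)=a_n$. On the $\delta$-neighbourhood of $a_0$, put $H_a=\sum_{n\ge1}(f\circ\phi_n)'$. These functions are uniformly Lipschitz, and $H_a(a_0)=H(a)$. For $y\in\Lambda$ near $a_0$, summing (\ref{subaction}) gives
$$u(y)\ge u(\phi_ny)+\sum_{k=1}^n\big(f(\phi_ky)-\beta(T)\big),$$
with equality when $y=a_0$. Subtracting and letting $n\to\infty$, we obtain $u(y)-u(a_0)\ge\int_{a_0}^yH_a$. Let $b$ be a second backward orbit in $Z$, with $b_0$ near $a_0$. Adding the inequalities for $a$ and for $b$ gives
\begin{equation}\label{monotone}
\int_{a_0}^{b_0}\big(H_a(z)-H_b(z)\big)\,dz\le0 .
\end{equation}

Call $(a,b)$ an \emph{$M$-pair} if $a_1$ and $b_1$ lie in different arcs $I_p$, while $a_0$ and $b_0$ lie in the same arc $I_w$ with $w\in\w_{M+1}$. Its \emph{type} is the pair of words of length $2M+1$ read along the forward orbits of $a_M$ and $b_M$.

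Any limit of $M$-pairs with $M\to\infty$ belongs to $P(K)$. Since $H$ is continuous and $T$ twists $K$, there is $c>0$ such that $|H(a)-H(b)|\ge c$ for all $M$-pairs, once $M$ is large. By (\ref{Hclose}), the type determines the values of $H_a-H_b$ on $I_w$ up to an error $C\lambda^{-M}$. So we can fix $M$ such that $H_a-H_b$ has constant sign on $I_w$, and this sign depends only on the type. Then (\ref{monotone}) gives the following order relation.
\begin{equation}\label{order}
\text{For each type, either all its pairs have $a_0\le b_0$, or all have $a_0\ge b_0$.}
\end{equation}

Say that a word $w\in\w_L$, with $L>M$, \emph{has} a given type if some $M$-pair of that type has $a_0,b_0\in I_w$. The left special words are exactly those that have at least one type. Suppose that distinct words $w,w'\in\w_L$ have a type in common, witnessed by $(a,b)$ and $(a',b')$. Then $(a,b')$ and $(a',b)$ are also $M$-pairs of that type. The arcs $I_w$ and $I_{w'}$ are disjoint, so these two pairs are strictly ordered in opposite ways. This contradicts (\ref{order}).

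Thus each type belongs to at most one word of each length. It is inherited by prefixes of length greater than $M$. So the words having a given type are prefixes of a single finite or infinite sequence.

There are finitely many types. Hence the number of left special words of length $L$ is bounded, which gives $\#\w_L\le CL$. For large $L$ the finite sequences have ended, and distinct infinite sequences have distinct prefixes of length $L$. This gives the second assertion.
\end{proof}

\begin{notation}
The \emph{Rauzy graph} $\Gamma_L$ has vertex set $\w_L$. Each word in $\w_{L+1}$ is an edge from its prefix to its suffix. Let $V_L$ be the space of \emph{circulations} on $\Gamma_L$, that is, of functions $c:\w_{L+1}\to\R$ with
$$\sum_pc(pw)=\sum_qc(wq)\quad\text{for all }w\in\w_L .$$
Here $c$ is taken to vanish on words outside the language. Define $\pi:V_{L+1}\to V_L$ by $(\pi c)(w)=\sum_qc(wq)=\sum_pc(pw)$. This map preserves the \emph{mass} $\sum_wc(w)$.
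\end{notation}

Since $Z$ is minimal, $\Gamma_L$ is strongly connected. So $V_L$ is spanned by the indicator functions of simple directed cycles, and
$$\dim V_L=\#\w_{L+1}-\#\w_L+1\ge2 .$$

\begin{lem}\label{distribution}
There are integers $L_1$ and $k\ge2$, and non-zero circulations $\Delta_L\in V_L$ of mass zero for $L\ge L_1$, with the following properties.
\begin{itemize}
\item[(a)] $\pi\Delta_{L+1}=\Delta_L$.
\item[(b)] $\Delta_L=\sum_{i=1}^kc_i\gamma_i$, where each $\gamma_i$ is the indicator of a simple cycle of length at most $CL$, and $|c_i|\le CL^{k-1}$.
\end{itemize}
\end{lem}

\begin{proof}
We claim that $\pi:V_{L+1}\to V_L$ is injective for large $L$. Suppose that $\pi c=0$, and let $pwq\in\w_{L+2}$, where $p,q$ are letters. If $wq$ is not left special, then $c(pwq)=(\pi c)(wq)=0$. If $wq$ is left special, then by Lemma \ref{special} no other word $wq'$ is left special. So $c(pwq')=0$ for $q'\ne q$, and $c(pwq)=(\pi c)(pw)=0$. This proves the claim.

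It follows that $\dim V_L$ is eventually non-increasing. So there are $L_1$ and $k\ge2$ such that, for $L\ge L_1$, the dimension equals $k$ and $\pi$ is an isomorphism. Choose a non-zero $\Delta_{L_1}\in V_{L_1}$ of mass zero, and define $\Delta_L$ by (a).

For (b), take a basis $\gamma_1,\ldots,\gamma_k$ of $V_L$ consisting of simple cycles. Their lengths are at most $\#\w_L\le CL$. Their images in $V_{L_1}$ are linearly independent integer vectors with entries at most $CL$. Some $k\times k$ minor of these vectors is a non-zero integer, so Cramer's rule gives $|c_i|\le CL^{k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
We continue to suppose that $Z$ is infinite. For each word $w$ in the language, choose $x_w\in Z\cap I_w$. For $g:\Lambda\to\R$ with $\|g\|<\infty$, put
$$\Delta(g)=\lim_{L\to\infty}\sum_{w\in\w_{L+1}}\Delta_L(w)\,g(x_w).$$
By Lemma \ref{distribution}, consecutive terms of this sequence differ by at most $CL^k\var_Lg$. So the limit exists, and
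\begin{equation}\label{bounded}
|\Delta(g)|\le C\|g\| .
\end{equation}

We first show that $\Delta(G_v)=0$ for every trigonometric polynomial $v$. Let $\gamma$ be a simple cycle in $\Gamma_L$ of length $N\le CL$, and let $x_0,\ldots,x_{N-1}$ be the points $x_w$ for its successive edges. They form a periodic $C\lambda^{-L}$-pseudo-orbit. By (R3), there is $p\in\Lambda$ with $T^Np=p$ and $d(T^ip,x_i)\le C\lambda^{-L}$ for all $i$, indices being taken modulo $N$. For $j\le L$, the points $T^jx_i$ and $x_{i+j}$ lie in the same one of the arcs $I_1,\ldots,I_m$. So $x_i$ and $T^ip$ are $L$-close when $L$ is large.

The Lipschitz function $\beta(T)-f-u+u\circ T$ vanishes on $Z$. Hence the measure $\nu$ on the orbit of $p$ has $D(\nu)\le C\lambda^{-L}$. By (\ref{quadratic}),
$$\Big|\sum_w\gamma(w)G_v(x_w)-Nb_v\Big|\le N\var_LG_v+N\Big|\int G_v\,d\nu-b_v\Big|\le CL\lambda^{-L/2},$$
where $C$ now depends on $v$. Apply this to the cycles in Lemma \ref{distribution}(b). The terms involving $b_v$ cancel, because $\Delta_L$ has mass zero. We obtain
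$$\Big|\sum_w\Delta_L(w)G_v(x_w)\Big|\le CL^k\lambda^{-L/2},$$
and so $\Delta(G_v)=0$. By (\ref{bounded}) and Lemma \ref{dependence}(b), the same holds for every smooth $v$.

Now choose $w_*\in\w_{L_1+1}$ with $\Delta_{L_1}(w_*)\ne0$. The set $Z\cap I_{w_*}$ is open and closed in $Z$, and it has zero Lebesgue measure. So there are smooth functions $\psi:\T\to[0,1]$, with $|\psi|$ arbitrarily small, that equal $1$ on $Z\cap I_{w_*}$ and $0$ on the rest of $Z$. For each of them, Lemma \ref{distribution}(a) gives $\Delta(\psi)=\Delta_{L_1}(w_*)$. Therefore
$$0<|\Delta_{L_1}(w_*)|=|\Delta(\psi-G_{v_\psi})|\le C\|\psi-G_{v_\psi}\| .$$
This contradicts Proposition \ref{realise}.

So $Z$ is a periodic orbit, and its invariant measure $\mu$ is maximizing. For uniqueness, take $v$ and $\kappa$ from Lemma \ref{locking}(a), and choose a trigonometric polynomial $\tilde v$ with $\|G_{\tilde v}-G_v\|\le\kappa$. By (\ref{quadratic}), every maximizing measure $\nu$ satisfies $\int G_{\tilde v}\,d\nu=b_{\tilde v}=\int G_{\tilde v}\,d\mu$. Lemma \ref{locking}(a) then gives $\nu=\mu$.
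\end{proof}

\section{Typical periodic optimization}\label{proofs}

The family $\K$ is countable, so the results of the last two sections can be combined:

\begin{prop}\label{ae}
For almost every member $S$ of a cube, if some $K\in\K$ is maximizable for $S$, then $S$ has a unique maximizing measure, and this measure is periodic.
\end{prop}

\begin{proof}
By Lemmas \ref{aeregular} and \ref{aetwist}, almost every $S$ is regular and twists every $K\in\K$. Apply Theorem \ref{core} with $S$ as the base map, and with the thin set $h_S(K)$.
\end{proof}

\begin{thm}\label{repeller} (Typical periodic optimization on repellers)

\noindent
For each $r\in\{2,3,\ldots,\infty\}$ and each sign $\sigma$, there is an open dense subset of $\U_r$ whose members have a unique maximizing measure, and this measure is periodic.
\end{thm}

\begin{proof}
Let $\mathcal V\subseteq\U_r$ be non-empty and open. By Proposition \ref{baire}, after shrinking $\mathcal V$ we may assume that a single $K\in\K$ is maximizable for every map in $\mathcal V$. Choose a smooth $T_*\in\mathcal V$, and numbers $\epsilon_j$ so small that the resulting cube lies in $\mathcal V$. By Proposition \ref{ae}, some member of this cube has a periodic maximizing measure. Take it as the base map. By Lemma \ref{locking}(b), the set $\mathcal V$ contains a non-empty open set of maps for which this is the only maximizing measure.
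\end{proof}

The conjecture of Jenkinson \& Morris follows at once.

\begin{proof}[Proof of Theorem \ref{expandingintro}]
Smooth maps are dense among $C^r$ expanding maps. For a smooth expanding map $T$ we may take $\Lambda=\T$, and then $\Lambda_S=\T$ for all $S\in\U$. Intersect the open dense subsets of $\U_r$ given by Theorem \ref{repeller} for the two signs. Then take the union over $T$.
\end{proof}

A circle map is \emph{hyperbolic} if it has finitely many hyperbolic attracting cycles, and is uniformly expanding on the complement of their basins. This is an open condition. Kozlovski, Shen \& van Strien \cite{KSS07} proved that it is dense in $C^r(\T,\T)$ for every $r$.

\begin{proof}[Proof of Theorem \ref{allmapsintro}]
It suffices to work in a neighbourhood of a smooth hyperbolic map $T$. Let $\Lambda$ be the complement of the basins, which is either empty or a repeller. For $S$ near $T$, each ergodic measure either lies on the continuation of an attracting cycle and has negative exponent, or lies on $\Lambda_S$ and has positive exponent.

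For an open dense set of such $S$, the attracting cycles have finite and pairwise distinct exponents. Indeed, their multipliers can be changed independently by perturbations that vanish on the cycles. If $\Lambda$ is non-empty, intersect this set with those given by Theorem \ref{repeller} for the two signs. For a map in the intersection, each extreme value of the exponent is attained by exactly one ergodic measure, and this measure is periodic. Uniqueness among all invariant measures follows by ergodic decomposition.
\end{proof}

The bump functions in Lemma \ref{entropy} are not available for analytic maps. In their place we use a theorem of Gao \& Shen \cite{GS24}: over a real analytic expanding circle map, all maximizing measures of a real analytic function have zero entropy, unless the function is cohomologous to a constant. (An orientation-reversing map may be replaced by its square here.)

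\begin{proof}[Proof of Theorem \ref{analyticintro}]
Write $T_t=T+\sum_jt_j\epsilon_je_j$. These maps are real analytic, and the set of $t$ for which $T_t$ is expanding is open in $\Theta$. It is covered by countably many boxes, each restricting only finitely many coordinates, whose maps lie in the neighbourhood $\U$ of some smooth expanding map. After an affine change of those coordinates, each box is a cube.

Fix such a cube, a member $S$ of it, and a sign $\sigma$. If $\log|S'|$ is cohomologous to a constant, then every invariant measure is maximizing, so every $K\in\K$ is maximizable for $S$. The family $\K$ is non-empty, since it has a member containing any given periodic orbit (see the proof of Lemma \ref{contained}). If $\log|S'|$ is not cohomologous to a constant, then some $K\in\K$ is maximizable for $S$, by \cite{GS24} and Lemma \ref{contained}. In both cases the hypothesis in Proposition \ref{ae} holds. The theorem follows by applying that proposition to each of the countably many cubes, with each sign.
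\end{proof}

\begin{rem}
Theorems \ref{expandingintro} and \ref{allmapsintro} fail for $r=1$, since a generic $C^1$ expanding map has a fully supported Lyapunov maximizing measure \cite{JM08}.
\end{rem}

\end{document}
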